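# Gelfand–Kirillov dimension and nilpotent orbits for $p$-adic Banach representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Gelfand–Kirillov dimension of an admissible Banach representation with an infinitesimal character, for every reductive group over $\mathbb Q_p$ and every prime $p$. It is half the dimension of the associated variety of the annihilator of the locally analytic vectors. Moreover, this variety contains a Galois-stable nilpotent orbit of top dimension. The upper bound comes from a Moy–Prasad argument carried out on the Fargues–Fontaine curve. The lower bound is a form of Gabber's inequality for completed enveloping algebras, which strengthens the Bernstein inequality of Ardakov–Wadsley.

**Contents.** 1. Introduction. 2. Definitions and main theorem. 3. Upper bound on dimension. 4. Lower bound on dimension. 5. Remarks. A. Appendix.

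## 1. Introduction

The size of an irreducible Harish-Chandra module can be measured in two ways. One can count its vectors, which gives the Gelfand–Kirillov dimension. One can also take its annihilator in the enveloping algebra, which gives a nilpotent orbit. The first invariant is half the dimension of the second [Vog].

Both invariants make sense for an admissible $p$-adic Banach representation $\Pi$ of a reductive group $G$ over $\mathbb Q_p$. Here the dimension $d(\Pi)$ counts the vectors modulo $p$ fixed by congruence subgroups, while the annihilator is that of the locally analytic vectors, in characteristic zero.

Much less is known in this setting. For semisimple $G$, and under restrictions on $p$, Ardakov–Wadsley [AW] showed that a nonzero $d(\Pi)$ is at least half the dimension of a minimal nilpotent orbit. When $\Pi$ has an infinitesimal character, Dospinescu–Paškūnas–Schraen [DPS] showed that $d(\Pi)<2n$, where $n>0$ is the dimension of the flag variety. The exact value has been found for $\mathrm{GL}_2(K)$ and for quaternion units, with $p$ odd. Sorgdrager [Sor] proved that it is at most $[K:\mathbb Q_p]$, and Zhao [Zha] proved equality for infinite-dimensional $\Pi$.

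Our goal is to find $d(\Pi)$ for all $G$ and all $p$. Theorem 2.1 says that the archimedean formula holds, and that the orbit satisfies a rationality condition. For instance, for $\mathrm{GL}_r(K)$ the dimension is $[K:\mathbb Q_p]\sum_{i<j}r_ir_j$ for some partition $(r_i)$ of $r$.

The starting point is an idea from Yang's categorical Moy–Prasad theory [Yan], which builds on [MP] and [CK]. In a Moy–Prasad quotient, a central element of the enveloping algebra is seen only through its symbol. At depths beyond that of the central character, the types that occur must therefore be unstable, and a destabilizing cocharacter controls them. We apply this to the congruence filtration of a $p$-adic group, with the whole annihilator in place of the centre.

In Section 2 we state the theorem and deduce its corollaries. In Section 3 we prove the upper bound. As the depth tends to infinity, the types of $\Pi$ assemble into a nilpotent Higgs field on the Fargues–Fontaine curve, and its destabilizing filtration bounds the number of parameters on which it depends.

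In Section 4 we prove the lower bound, which needs different tools. We attach a harmonic polynomial to $\Pi$ by means of translation functors. Its degree is bounded below in terms of $d(\Pi)$, and above in terms of the annihilator.

### 1.1. Notation

Throughout, $G$ is a connected reductive group over $\mathbb Q_p$, with Lie algebra $\mathfrak g$ of dimension $g$. The dimension of its flag variety over $\overline{\mathbb Q}_p$ is $n$. We identify $\mathfrak g$ with $\mathfrak g^*$ by an invariant form. Orbits are taken over $\overline{\mathbb Q}_p$, and *Galois-stable* refers to $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.

A module is *$Z(\mathfrak g)$-finite* if it is killed by an ideal of finite codimension in the centre of $U(\mathfrak g)$. For an ideal $I\subseteq U(\mathfrak g)$, we write $V(I)$ for the zero set of its symbols. Thus $\dim V(I)=\operatorname{GKdim}U(\mathfrak g)/I$.

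## 2. Definitions and main theorem

### 2.1. Dimension and annihilator

Let $\Pi\neq0$ be an admissible Banach representation of an open subgroup of $G(\mathbb Q_p)$, with coefficients in a finite extension $E\subset\overline{\mathbb Q}_p$ of $\mathbb Q_p$. Choose a uniform open subgroup $H$. Let $\Lambda=\mathbb Z_p[[H]]$, with maximal ideal $\mathfrak m$, and shrink $H$ so that $\operatorname{gr}\Lambda$ is commutative. Choose an ordered basis $h_1,\dots,h_g$ of $H$, and put $b_i=h_i-1$ and $Y_i=\log h_i$. Then $\operatorname{gr}(\Lambda/p)=\mathbb F_p[b_1,\dots,b_g]$.

The dual of an $H$-stable unit ball in $\Pi$ is a finitely generated $p$-torsion-free $\Lambda$-module $M$. The Gelfand–Kirillov dimension $d(\Pi)=d(M)$ is the dimension of the support of $\operatorname{gr}(M/p)$. Equivalently, the dimension of $M/(p,\mathfrak m^j)M$ grows like $j^{d(M)}$. This number does not depend on the choices [DPS, §3].

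The space $\Pi^{\rm la}$ of locally analytic vectors is dual to $M^{\rm an}=D(H)\otimes_\Lambda M$, where $D(H)$ is the distribution algebra [ST, Theorem 7.1]. Let $V(\Pi)$ be the associated variety of the annihilator of $\Pi^{\rm la}$ in $U(\mathfrak g_E)$. Let $I$ be the annihilator of $M^{\rm an}$ in $U(\mathfrak g)$. Then $V(I)$ is the union of the Galois conjugates of $V(\Pi)$. In the $Z(\mathfrak g)$-finite case, it is a union of nilpotent orbits.

### 2.2. Statement of the main theorem

**Theorem 2.1.** *Assume that $\Pi^{\rm la}$ is $Z(\mathfrak g)$-finite, for example that it has an infinitesimal character. Then*
$$d(\Pi)=\tfrac12\dim V(\Pi).$$
*Moreover, $V(\Pi)$ contains a Galois-stable nilpotent orbit of dimension $2d(\Pi)$.*

This is the combination of Theorems 3.1 and 4.1 below. We first give two consequences. In both, $G=\operatorname{Res}_{K/\mathbb Q_p}G'$, so that $\mathfrak g_{\overline{\mathbb Q}_p}=\bigoplus_\sigma\mathfrak g'_\sigma$ is a sum over the embeddings of $K$.

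**Corollary 2.2.** *Under the assumption of Theorem 2.1, we have $d(\Pi)=\frac12[K:\mathbb Q_p]\dim\mathbb O'$ for a nilpotent orbit $\mathbb O'$ of $G'_{\overline K}$.*

*Proof.* The Galois group permutes the factors of a Galois-stable orbit transitively, so they all have the same dimension. ∎

**Corollary 2.3.** *Suppose $\Pi^{\rm la}$ has an infinitesimal character, with Harish-Chandra parameter $(\lambda_\sigma)$. Suppose that for one embedding $\sigma$, no coroot takes a nonzero integer value on $\lambda_\sigma$. Then $d(\Pi)=n$, and $\Pi$ has finite length over every compact open subgroup.*

*Proof.* By Duflo's theorem, the minimal primes over the annihilator are annihilators of simple highest weight modules. Such a module is an external tensor product, and its $\sigma$-factor is a Verma module. So every orbit of top dimension in $V(\Pi)$ has regular $\sigma$-factor. The Galois-stable one is therefore regular, and $d(\Pi)=n$.

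The same holds for every nonzero subquotient over a compact open subgroup. The multiplicity of $\operatorname{gr}(M/p)$ in dimension $n$ is additive in exact sequences, so it bounds the length. ∎

### 2.3. An auxiliary lemma

The Rees ring of $\mathfrak m$ is Noetherian, since $\Lambda$ is complete and $\operatorname{gr}\Lambda$ is Noetherian [LvO, Ch. II]. By Artin–Rees, there is an integer $c\ge2$ with
$$pM\cap\mathfrak m^jM\subseteq p\,\mathfrak m^{j-c}M\quad\text{for all }j,\tag{1}$$
where $\mathfrak m^j=\Lambda$ for $j\le0$. For $0<s<1/c$, put
$$\mathrm{Fil}_s^tM=\sum_{i,j\ge0,\ i+sj\ge t}p^i\mathfrak m^jM.$$
On $\Lambda$ itself, this is the filtration given by $\operatorname{val}_s(\sum c_\alpha b^\alpha)=\min(v_p(c_\alpha)+s|\alpha|)$.

For $a\in\Lambda$, let $o_s(a)$ be the supremum of those $u$ for which $a\,\mathrm{Fil}_s^tM\subseteq\mathrm{Fil}_s^{t+u}M$ for all $t$. Define $o(a)$ in the same way from the $\mathfrak m$-adic filtration on $M/p$.

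**Lemma 2.4.** *If $py\in\mathrm{Fil}^t_sM$, then $y\in\mathrm{Fil}^{t-1}_sM$. Hence $o_s(pa)=1+o_s(a)$. Furthermore,*
$$\min(s\,o(a),\,1-cs)\le o_s(a)\le s\,o(a).$$

*Proof.* Let $j=\lceil t/s\rceil$, so that $\mathrm{Fil}^t_sM=\mathfrak m^jM+p\,\mathrm{Fil}^{t-1}_sM$. Write $py=y_0+py_1$ accordingly. By (1), $y-y_1\in\mathfrak m^{j-c}M\subseteq\mathrm{Fil}_s^{t-1}M$. This proves the first claim.

Reducing modulo $p$ gives the upper bound on $o_s(a)$. For the lower bound, take $y\in\mathfrak m^jM$ and an integer $0\le k\le o(a)$. Write $ay=y'+pz$ with $y'\in\mathfrak m^{j+k}M$. Then $pz\in\mathfrak m^jM$, so $pz\in\mathrm{Fil}_s^{sj+1-cs}M$ by (1). ∎

The filtration thus extends to $M[1/p]$. We denote the separated completion by $M_s$. It is a Banach module over $D(H)$, and $M^{\rm an}=\varprojlim M_s$, with dense transition maps [ST, §4]. In particular $I=\bigcap_s\operatorname{Ann}M_s$. Compare [Sor], where the first claim of the lemma is proved in terms of graded modules.

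## 3. Upper bound on dimension

### 3.1. Review

Let $F$ be a complete algebraically closed field of characteristic $p$, with nontrivial valuation $v$. The ring $B_F$ is the completion of $W(\mathcal O_F)[1/p,1/[\varpi]]$ for the valuations
$$v_\sigma\Big(\sum p^i[f_i]\Big)=\min_i\big(i+\sigma v(f_i)\big),\qquad\sigma>0.$$
Put $P_F^m=B_F^{\varphi=p^m}$ and $X=\operatorname{Proj}\bigoplus_{m\geq 0}P_F^m$. We use the following facts from [FF].

1. Each $v_\sigma$ is multiplicative, and finite on nonzero elements. The function $\sigma\mapsto v_\sigma(f)$ is concave, and $v_\sigma(\varphi f)=v_{p\sigma}(f)$.
2. The scheme $X$ is integral, regular and Noetherian of dimension one. We have $H^0(\mathcal O(m))=P_F^m$ and $P_F^0=\mathbb Q_p$. The map $\varepsilon\mapsto\log[\varepsilon]$ is a bijection $1+\mathfrak m_F\to P_F^1$.
3. A nonzero $t\in P_F^1$ vanishes at one point, whose residue field $C$ is an untilt of $F$. For $m\ge1$, there is an exact sequence $0\to P_F^{m-1}\xrightarrow{t}P_F^m\xrightarrow{\theta}C\to0$.
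4. Every vector bundle is a sum of stable bundles $\mathcal O(a/h)$, of rank $h$ and degree $a$. Such a bundle has nonzero sections exactly when $a\ge0$.
5. Pullback is an exact functor from vector bundles to finite free $B_F$-modules with a $\varphi$-semilinear automorphism. It sends $\mathcal O(m)$ to $(B_F,p^{-m}\varphi)$. The image of $\mathcal O(a/h)$ has a basis on which the $h$-th power of the automorphism is $p^{-a}$.

A *Higgs field* will mean an element $\xi\in\mathfrak g^*\otimes P_F^1$. Write $\xi(Y_i)=\log[\varepsilon_i]$. We let $\operatorname{trd}(\xi)$ be the transcendence degree over $\mathbb F_p$ of the residue field of the valued field $\mathbb F_p(\varepsilon_1,\dots,\varepsilon_g)$.

### 3.2. Statement of result

**Theorem 3.1.** *If $M^{\rm an}$ is $Z(\mathfrak g)$-finite, then $V(I)$ contains a Galois-stable orbit of dimension at least $2d(M)$.*

We deduce this from two propositions.

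**Proposition 3.2.** *If $d(M)\ge1$, then for some $F$ there is a Higgs field $\xi$ on which all symbols of elements of $I$ vanish, with $\operatorname{trd}(\xi)\ge d(M)-1$.*

**Proposition 3.3.** *Suppose the value of a Higgs field $\xi$ at the generic point of $X$ lies in a nilpotent orbit $\mathbb O$. Then $\mathbb O$ is Galois-stable, and $\operatorname{trd}(\xi)\le\frac12\dim\mathbb O+1$.*

### 3.3. Reduction step

Put $d=d(M)$. If $d=0$, the zero orbit proves Theorem 3.1.

Otherwise, consider the completed tensor cube of $M$, as a module over $\mathbb Z_p[[H^3]]$. It is $p$-torsion-free of dimension $3d$. Each of the three copies of $I$ kills the pure tensors in its analytification. These span a dense subspace, so each copy kills the whole analytification.

The two propositions, applied to $G^3$, now give Galois-stable orbits $\mathbb O_1,\mathbb O_2,\mathbb O_3\subseteq V(I)$ with
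$$3d-1\le\sum_i\tfrac12\dim\mathbb O_i+1.$$
The numbers $\frac12\dim\mathbb O_i$ are integers, so one of them is at least $d$. This proves Theorem 3.1.

### 3.4. Proof of Proposition 3.2

#### 3.4.1. Passing to infinite depth

Deep congruence subgroups are nearly commutative, so their operator norms have a commutative limit. Let
$$R=\mathbb Z_p[T_1^{\pm1/p^\infty},\dots,T_g^{\pm1/p^\infty}].$$
The ring $\overline R=R/p$ is perfect, and the $p$-adic completion of $R$ is $W(\overline R)$. For $f\in R$ and $m\gg0$, define $f^{(m)}\in\Lambda$ by the linear substitution $T^a\mapsto h_1^{p^ma_1}\cdots h_g^{p^ma_g}$. Put
$$\nu(f)=\liminf_mp^{-m}o(f^{(m)}),\qquad w_\sigma(f)=\liminf_mo_{\sigma/p^m}(f^{(m)}).$$
These functions are nonnegative and ultrametric, and $\nu$ factors through $\overline R$.

They also satisfy $\nu(ff')\ge\nu(f)+\nu(f')$ and $w_\sigma(ff')\ge w_\sigma(f)+w_\sigma(f')$. Indeed, $[H^{p^j},H^{p^j}]\subseteq H^{p^{2j}}$. So $(ff')^{(m)}-f^{(m)}f'^{(m)}$ lies in the ideal generated by the elements $h^{p^l}-1$, where $h\in H$ and $l=2m-O(1)$. Modulo $p$, these elements lie in $\mathfrak m^{p^l}$. The binomial theorem gives
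$$\operatorname{val}_s(h^{p^l}-1)\ge\min_{0\le j\le l}(l-j+p^js),\tag{2}$$
and this tends to infinity with $m$ when $s=\sigma/p^m$. The error is therefore negligible in both limits.

In $\overline R$ we have $f^p=f(T^p)$, and $f(T^p)^{(m)}=f^{(m+1)}$. Hence $\nu(f^p)=p\,\nu(f)$. Lemma 2.4 gives
$$w_\sigma(pf)=1+w_\sigma(f),\qquad\min(\sigma\nu(\bar f),1)\le w_\sigma(f)\le\sigma\nu(\bar f).\tag{3}$$
By continuity, $w_\sigma$ extends to $W(\overline R)$, and (3) still holds there.

**Lemma 3.4.** *Let $a=\sum_{i\geq 0}p^i[f_i]\in W(\overline R)$. For all but countably many $\sigma$, we have $w_\sigma(a)=\min_i(i+\sigma\nu(f_i))$.*

*Proof.* By (3),
$$w_\sigma([f])\ge p^kw_\sigma([f^{1/p^k}])\ge\min(\sigma\nu(f),p^k)$$
for every $k$. With the upper bound in (3), this gives $w_\sigma([f])=\sigma\nu(f)$. So $w_\sigma(p^i[f_i])=i+\sigma\nu(f_i)$. Outside a countable set of $\sigma$, the finite values among these are distinct, and the ultrametric inequality is an equality. ∎

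#### 3.4.2. Construction of the Higgs field

Let $\mathfrak p\subset\mathbb F_p[b]$ be a homogeneous prime of dimension $d=d(M)$ in the support of $\operatorname{gr}(M/p)$. For homogeneous $f\in\mathbb F_p[b]$, write $\tilde f=f(T_1-1,\dots,T_g-1)\in\overline R$. The element $\tilde f^{(m)}$ has symbol $f^{p^m}$. If $f\notin\mathfrak p$, this symbol does not kill $\operatorname{gr}(M/p)$. So $\nu(\tilde f)\ge\deg f$ always, with equality when $f\notin\mathfrak p$.

The multiplicative valuations $v\ge\nu$ on $\overline R$ form a compact space. The spectral radius of any given element is attained at one of them [Ber, Theorems 1.2.1 and 1.3.1]. Apply this to finite products of elements $\tilde f$ with $f\notin\mathfrak p$. By compactness, there is a single $v\ge\nu$ with
$$v(\tilde f)=\deg f\quad\text{for all homogeneous }f\notin\mathfrak p.$$

Let $F$ be a completed algebraic closure of the valued field defined by $v$. Let $\varepsilon_i\in1+\mathfrak m_F$ be the image of $T_i$, and define $\xi$ by $\xi(Y_i)=\log[\varepsilon_i]$.

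Choose homogeneous $f_1,\dots,f_d$ of the same positive degree, algebraically independent modulo $\mathfrak p$. A nonzero form in the $f_i$ lies outside $\mathfrak p$, so its valuation equals its degree in $b$. The residues of $\tilde f_2/\tilde f_1,\dots,\tilde f_d/\tilde f_1$ are therefore algebraically independent. Hence $\operatorname{trd}(\xi)\ge d-1$.

#### 3.4.3. Vanishing of symbols

Let $u\in I$ have degree $e$ and symbol $Q$. After scaling, $Q$ has coefficients in $\mathbb Z_p$ as a polynomial in the $Y_i$. Put
$$a_k=Q(T_1^{p^k}-1,\dots,T_g^{p^k}-1)\in R.$$

Fix $\sigma$, and let $s=\sigma/p^m$. By (2), $\operatorname{val}_s(h_i^{p^m}-1)\ge\min(\sigma,1)$. Hence $\operatorname{val}_s(p^mY_i)$ is bounded below independently of $m$. For the same reason, $p^{-k}(h_i^{p^{m+k}}-1)$ converges to $p^mY_i$ as $k\to\infty$, uniformly in $m$. Evaluating $Q$ with ordered monomials, we get
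$$\operatorname{val}_s\big(p^{-ke}a_k^{(m)}-Q(p^mY)\big)\ge\eta_k,$$
where $\eta_k\to\infty$ does not depend on $m$.

Now $Q(p^mY)=p^{me}u+p^{me}u'$, with $u'$ of degree less than $e$. The first term kills $M_s$. The second has valuation at least $m-O(1)$. Thus $w_\sigma(a_k)\ge ke+\eta_k$.

Choose $\sigma$ so that Lemma 3.4 applies to every $a_k$. Since $v\ge\nu$, the image of $p^{-ke}a_k$ in $B_F$ has $v_\sigma\ge\eta_k$. These images converge to $Q(\xi)$, so $Q(\xi)=0$. ∎

### 3.5. Proof of Proposition 3.3

#### 3.5.1. Outline

We write equations for $\xi$ whose tangent bundle has degree at most $\frac12\dim\mathbb O$. We then add conditions one at a time until no tangent vectors remain. Each condition costs at most one in transcendence degree.

Let $F'\subseteq F$ be a complete algebraically closed subfield with nontrivial valuation. A *system over $F'$* is a finite set of homogeneous polynomials over the graded ring $\bigoplus P^m_{F'}$, in variables of weights $m_a\ge0$, together with a solution $z_a\in P_F^{m_a}$. The Jacobian at $z$ is a map of vector bundles on $X$ with source $\bigoplus\mathcal O(m_a)$. Denote its kernel by $\mathcal K$.

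The following lemma is proved in §3.5.4.

**Lemma 3.5.** *Suppose $H^0(X,\mathcal K)=0$. If a coordinate of weight one is $z_a=\log[\varepsilon]$, then $\varepsilon\in F'$.*

#### 3.5.2. The destabilizing filtration

Since $X$ is normal and $H^0(\mathcal O)=\mathbb Q_p$, the field $\mathbb Q_p$ is algebraically closed in the function field of $X$. So $\mathbb O$ is Galois-stable.

Saturate the Jacobson–Morozov filtration of the generic value of $\xi$. This gives subbundles $\mathfrak g_{\ge i}\subseteq\mathfrak g\otimes\mathcal O$, with $\mathfrak g_{\ge i}^\perp=\mathfrak g_{\ge1-i}$. Put $\mathfrak g_i=\mathfrak g_{\ge i}/\mathfrak g_{\ge i+1}$. If $\mathfrak g_{\ge0}$ has rank $r$, its determinant is spanned by a nowhere vanishing section $\eta$ of $(\wedge^r\mathfrak g)(m)$, for some $m\ge0$.

Consider the pairs consisting of an element of $\mathbb O$ and a generator of the determinant of its Jacobson–Morozov parabolic. They form a single orbit of $G\times\mathbb G_m$ in $\mathfrak g\times\wedge^r\mathfrak g$. The ideal of its closure has bihomogeneous generators over $\mathbb Q_p$. These form a system with solution $(\xi,\eta)$.

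The generic fibre of $\mathcal K$ is the tangent space of this orbit. It is spanned by the global sections $([x,\xi],x\eta)$, for $x\in\mathfrak g$, and $(0,\eta)$. So all slopes of $\mathcal K$ are nonnegative.

The intersection of $\mathcal K$ with $\mathfrak g(1)$ is $\mathfrak g_{\ge2}(1)$, because generically $[\mathfrak g_{\ge0},\xi]=\mathfrak g_{\ge2}$. The parabolics of a given type form a projective variety, so every fibre of $\mathfrak g_{\ge0}$ is parabolic, and hence self-normalizing. Therefore $\eta$ and the $x\eta$ span a subbundle of $(\wedge^r\mathfrak g)(m)$, which is an extension of $\mathfrak g/\mathfrak g_{\ge0}\cong\mathfrak g_{\ge1}^\vee$ by $\mathcal O$. The quotient $\mathcal K/\mathfrak g_{\ge2}(1)$ is a subsheaf of full rank in it. Thus
$$\deg\mathcal K\le\deg\mathfrak g_{\ge2}+\operatorname{rk}\mathfrak g_{\ge2}-\deg\mathfrak g_{\ge1}=\operatorname{rk}\mathfrak g_{\ge2}-\deg\mathfrak g_1.$$

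The map $\operatorname{ad}\xi:\mathfrak g_1^\vee\cong\mathfrak g_{-1}\to\mathfrak g_1(1)$ is generically an isomorphism, so $-\deg\mathfrak g_1\le\frac12\operatorname{rk}\mathfrak g_1$. We conclude that
$$\deg\mathcal K\le\operatorname{rk}\mathfrak g_{\ge2}+\tfrac12\operatorname{rk}\mathfrak g_1=\tfrac12\dim\mathbb O.\tag{4}$$

#### 3.5.3. Adding conditions

Let $F_0\subseteq F$ be the completed algebraic closure of $\mathbb F_p((\varpi))$, for some nonzero $\varpi\in\mathfrak m_F$. Its residue field is $\overline{\mathbb F}_p$. Fix a nonzero $t\in P^1_{F_0}$. It defines a point $\infty\in X$, and untilts $C_0\subseteq C$ of $F_0\subseteq F$. Tilting matches the complete algebraically closed intermediate fields on the two sides, and preserves their residue fields [Sch].

Take a system over some $F'\supseteq F_0$, with untilt $C'$. Let $\ell=\sum c_aZ_a$ be a linear form with $c_a\in C_0$. Choose $m>\max m_a$, and lift $c_a$ to $\tilde c_a\in P_{F_0}^{m-m_a}$. Let $F''$ be the tilt of the completed algebraic closure of $C'(\sum c_a\theta(z_a))$. Its residue field has transcendence degree at most one over that of $F'$.

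By fact 3, we can write
$$\sum\tilde c_az_a=\gamma+tz_0,\qquad\gamma\in P^m_{F''},\quad z_0\in P_F^{m-1}.$$
Adjoin the variable $Z_0$ and the equation $\sum\tilde c_aZ_a=\gamma+tZ_0$. The result is a system over $F''$. Its kernel is the subsheaf of $\mathcal K$ on which $\ell$ vanishes at $\infty$.

Let $\mathcal K^+$ be the sum of the summands of $\mathcal K$ of positive slope. Its degree is the largest degree of a subsheaf of $\mathcal K$, and any subsheaf of that degree contains it. If $\mathcal K^+\neq0$, take for $\ell$ a coordinate that is nonzero on the fibre $\mathcal K^+_\infty$. The construction then lowers $\deg\mathcal K^+$. By (4), after at most $\frac12\dim\mathbb O$ steps all slopes are nonpositive.

At that point, $H^0(\mathcal K)$ is finite-dimensional over $\mathbb Q_p$ and injects into $\mathcal K_\infty$. Let $U\subset C$ be the $\mathbb Q_p$-span of the coordinates of its elements. We choose nonzero $c_a\in C_0$ successively so that the sum $\sum c_aU$ is direct. This is possible: each choice must avoid a countable union of compact sets, and $C_0$ is not such a union, by Baire's theorem.

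The resulting form $\ell$ is injective on $H^0(\mathcal K)$. One more step therefore gives a kernel with no sections. By Lemma 3.5, all the $\varepsilon_i$ lie in a field whose residue field has transcendence degree at most $\frac12\dim\mathbb O+1$. ∎

#### 3.5.4. Proof of Lemma 3.5

As $F'$ is algebraically closed, the tensor norm on $F\widehat\otimes_{F'}F$ is multiplicative [Poi, Corollaire 3.14]. This ring thus has no nontrivial idempotents, so its Berkovich spectrum $\mathcal T$ is connected [Ber, Corollary 7.4.2].

A point $\tau\in\mathcal T$ gives two embeddings $\iota_1,\iota_2$ of $F$ into a complete algebraically closed field $F_\tau$. They agree on $F'$, so $\iota_1z$ and $\iota_2z$ solve the same equations. Put $u(\tau)=\iota_2z-\iota_1z$.

The function $\tau\mapsto\max_ap^{-v_1(u_a(\tau))}$ is continuous. This is clear when the $z_a$ are replaced by finite sums $\sum p^i[f_i]$, and the general case follows by uniform approximation. The function vanishes at the diagonal point. We claim that it vanishes everywhere.

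If not, connectedness gives points $\tau_j$ where it is nonzero and tends to zero. Choose integers $k_j\to\infty$ so that $u_j=p^{-k_j}u(\tau_j)$ satisfies $0\le\min_av_1(u_{j,a})<1$. We have $\varphi u_{j,a}=p^{m_a}u_{j,a}$. By fact 1, it follows that $v_\sigma(u_{j,a})$ is bounded below in $j$, for each $\sigma$.

Let $\mathcal B$ be the ring of sequences $f_j\in B_{F_{\tau_j}}$ that are bounded for each $v_\sigma$, modulo those tending to zero for each $v_\sigma$. It is a $B_F$-algebra through $\iota_1$, and it carries a Frobenius. For $f\in\mathcal B$, the function $\bar v_\sigma(f)=\liminf_jv_\sigma(f_j)$ is concave in $\sigma$. So it is finite everywhere unless $f=0$. By multiplicativity of $v_\sigma$, the $B_F$-module $\mathcal B$ is torsion-free.

The sequence $(u_j)$ defines a nonzero vector $u$ over $\mathcal B$, fixed by $(p^{-m_a}\varphi)_a$. Taylor's formula shows that the Jacobian sends $u_j$ to $p^{k_j}$ times a bounded sequence. Hence the Jacobian kills $u$. The bundle $\bigoplus\mathcal O(m_a)/\mathcal K$ maps injectively to the target of the Jacobian. As $\mathcal B$ is torsion-free, this map stays injective over $\mathcal B$. So $u$ lies in the pullback of $\mathcal K$ to $\mathcal B$.

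All slopes of $\mathcal K$ are negative. By fact 5, a nonzero coordinate $f$ of $u$ in the standard basis satisfies $\varphi^hf=p^{-a}f$, with $a,h>0$. This gives
$$\bar v_{p^h\sigma}(f)=\bar v_\sigma(f)-a\quad\text{for all }\sigma.$$
The values at $\sigma=1,p^h,p^{2h}$ contradict concavity. This proves the claim.

Finally, take $\tau$ to be the tensor norm itself. Injectivity of $\log[\,\cdot\,]$ gives $\varepsilon\otimes1=1\otimes\varepsilon$, so $\varepsilon\in F'$. ∎

## 4. Lower bound on dimension

### 4.1. Review

#### 4.1.1. Completed enveloping algebras

In this section $E$ is a sufficiently large finite extension of $\mathbb Q_p$, with uniformizer $\pi$ and residue field $k$. Let $L\subset\mathfrak g_E$ be the sum of a lattice in the centre and the Lie algebra of the simply connected Chevalley group over $\mathcal O_E$. Put $U=U(\mathfrak g_E)$.

For $m\ge1$, let $A$ be the $p$-adic completion of $U(p^mL)$. Then $A/\pi$ is the coordinate ring of an affine space $\mathbb A$ over $k$.

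Let $N$ be a finitely generated $A[1/p]$-module, and $N^+$ a finitely generated $A$-lattice in it. Let $d(N)$ be the dimension of the support of $N^+/\pi$. For a fixed $d\ge d(N)$, let $e(N)$ be the sum of the lengths of $N^+/\pi$ at the generic points of its $d$-dimensional components. These numbers do not depend on the lattice, and $e$ is additive.

Let $V$ be a finite-dimensional representation of the derived algebra. Then $p^mL$ acts trivially modulo $\pi$ on an $L$-stable lattice in $V$. Hence
$$d(V\otimes N)=d(N),\qquad e(V\otimes N)=\dim V\cdot e(N).\tag{5}$$

Finally, put $\delta(N)=\frac12\operatorname{GKdim}(U/\operatorname{Ann}N)$. The value of $\delta$ on an extension is the maximum of its values on the two ends. Also $\delta(V\otimes N)\le\delta(N)$.

#### 4.1.2. Projective functors

Suppose $\mathfrak g$ is semisimple, with weight lattice $\Gamma$. Let $\Delta(\nu)$, $L(\nu)$ and $P(\nu)$ be the Verma, simple and indecomposable projective objects of category $\mathcal O$ attached to the highest weight $\nu-\rho$. Call $\lambda$ *dominant* if no positive coroot takes a negative integer value on it. Let $W_\lambda$ be its integral Weyl group, and $U_\lambda$ the corresponding central quotient of $U$.

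A *projective functor* on $U_\lambda$-modules is a direct summand of some $V\otimes-$. We use the following results of [BG] and [Jan, Kap. 4–6]. Here $\lambda$ is regular dominant, and $\mathcal C$ is the part of category $\mathcal O$ with weights in $\lambda+\Gamma$.

- **(P1)** Evaluation at $\Delta(\lambda)$ is a bijection between isomorphism classes of projective functors and of projective objects of $\mathcal C$. Write $\theta_\nu$ for the functor corresponding to $P(\nu)$.
- **(P2)** The functor $-\otimes_U\Delta(\lambda)$ is an equivalence from finitely generated ad-finite $(U,U_\lambda)$-bimodules to $\mathcal C$. It preserves left annihilators. Finitely generated ad-finite bimodules that are $Z(\mathfrak g)$-finite have finite length.
- **(P3)** For regular dominant $\mu\in\lambda+\Gamma$, the translation functor $T_\lambda^\mu$ is an equivalence with inverse $T_\mu^\lambda$. For $y\in W_\lambda$, it sends $\Delta(y\lambda)$, $L(y\lambda)$, $P(y\lambda)$ to $\Delta(y\mu)$, $L(y\mu)$, $P(y\mu)$. If $\lambda$ is only dominant, then $T_\mu^\lambda T_\lambda^\mu$ is a nonzero multiple of the identity.

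We also use Joseph's theorem that $\operatorname{GKdim}U/\operatorname{Ann}L(\nu)=2\operatorname{GKdim}L(\nu)$ [Jan, Kap. 10].

Projective functors, and natural maps between them, are given by matrices with entries in $U$. They therefore act on finitely generated $A[1/p]$-modules.

### 4.2. Statement of result

**Theorem 4.1.** *If $M^{\rm an}$ is $Z(\mathfrak g)$-finite, then $\dim V(I)\le2d(M)$.*

This follows from an analogue of Gabber's inequality for $A$.

**Theorem 4.2.** *Let $N\ne0$ be a finitely generated $Z(\mathfrak g)$-finite $A[1/p]$-module. Suppose that its infinitesimal characters have parameters $\lambda$ defined over $E$, with $p^m\lambda$ integral on the Cartan part of $L$. Then $\delta(N)\le d(N)$.*

### 4.3. Reduction step

We deduce Theorem 4.1 from Theorem 4.2. The ideals $\operatorname{Ann}M_s$ decrease to $I$ as $s\to0$. The bimodule $U(\mathfrak g)/I$ has finite length, so $I=\operatorname{Ann}M_s$ for some $s$.

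Choose $m$ so that $p^mL$ acts on $E\otimes M_s$ with norm at most one, and so that the condition on the parameters holds. Then $A$ acts on $E\otimes M_s$. For $l$ large, each $b_i'=h_i^{p^l}-1$ acts as $\exp(p^lY_i)-1\in pA$.

Let $\mathfrak m'$ be the maximal ideal of $\mathbb Z_p[[H^{p^l}]]$, and let $y_1,\dots,y_q$ generate $M$ over this ring. Put
$$N^+=\sum Ay_i\subseteq E\otimes M_s,\qquad N=N^+[1/p].$$
Then $\mathfrak m'^jM$ maps into $p^jN^+$ for all $j\geq 0$. In particular $N$ is dense, so $2\delta(N)=\dim V(I)$. It remains to show that $d(N)\le d(M)$.

Choose an integer $c'\geq 0$ such that $p^mL$ lies in $p^{-c'}$ times the $\mathcal O_E$-span of the $\log(1+b_i')$. Expand a monomial of degree at most $j$ in $p^mL$ as a series of words in the $b_i'$. Since $v_p(r)\le r/2$ for all $r\ge1$, a word of length $r$ has coefficient of valuation at least $-c'j-r/2$. Terms with $r\ge2c'j+2$ therefore send each $y_i$ into $pN^+$.

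It follows that the span in $N^+/\pi$ of these monomials applied to the $y_i$ is contained in the image of $p^{-2c'j-1}\mathcal O_E\otimes M$ in $N/\pi N^+$. The submodule $\mathfrak m'^{\,2c'j+2}M$ contributes nothing to this image. So the image is generated over $\mathcal O_E$ by
$$\dim M/(p,\mathfrak m'^{\,2c'j+2})M=O(j^{d(M)})$$
elements. As $\mathcal O_E$ is a discrete valuation ring, the same bound holds for its submodules. Hence $d(N)\le d(M)$.

### 4.4. Proof of Theorem 4.2

#### 4.4.1. Preparing the module

We may replace $N$ by any module with the same $\delta$ and no larger $d$. Passing to a subquotient, we assume that $N$ has an infinitesimal character, with dominant parameter $\lambda$. The centre of $\mathfrak g$ then acts by scalars, so we may assume that $\mathfrak g$ is semisimple.

By (P3) and (5), the functor $T_\lambda^{\lambda+\rho}$ preserves $d$ and $\delta$. Applying it and passing to a subquotient again, we assume that $\lambda$ is regular.

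If $J$ is an ideal of $U$, then $JN$ is an $A[1/p]$-submodule. Indeed, it is the image of $V\otimes N$, for a finite-dimensional ad-stable generating subspace $V\subset J$.

The ideal $\operatorname{Ann}N$ contains a product of primes minimal over it. So some subquotient with the same $\delta$ is killed by one such prime $J$. Its annihilator is exactly $J$, because proper quotients of $U/J$ have smaller Gelfand–Kirillov dimension. Replace $N$ by this subquotient.

Let $J'/J$ be a minimal nonzero ideal of $U/J$. Since $J$ is prime, this ideal is idempotent, and $J'N$ still has annihilator $J$. Replacing $N$ by $J'N$, we get $J'N=N$.

By (P2), the simple bimodule $J'/J$ corresponds to $L(w_1\lambda)$ for some $w_1\in W_\lambda$, and this module has annihilator $J$. The surjection $P(w_1\lambda)\to L(w_1\lambda)$ gives a surjection $\theta_{w_1\lambda}(U_\lambda)\to J'/J$. Tensoring with $N$, and using Joseph's theorem, we obtain
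$$\theta_{w_1\lambda}N\twoheadrightarrow N,\qquad\operatorname{GKdim}L(w_1\lambda)=\delta(N).\tag{6}$$

From now on $d=d(N)$, and multiplicities $e$ are taken in dimension $d$.

#### 4.4.2. The multiplicity polynomial

The classes $[P(\nu)]$ form a basis of $K_0(\mathcal C)$. So there is a linear functional on $K_0(\mathcal C)$ sending $[P(\nu)]$ to $e(\theta_\nu N)$. Let $f(\nu)$ be its value on $[\Delta(\nu)]$. By (5) and (P1),
$$\sum_\gamma\dim V_\gamma\cdot f(\nu+\gamma)=\dim V\cdot f(\nu)\tag{7}$$
for every finite-dimensional $V$. Also $f(\lambda)=e(N)>0$.

The functions $\operatorname{ch}V-\dim V$ on the maximal torus have the identity as their only common zero. So the ideal they generate in $\mathbb Q[\Gamma]$ contains a power of the augmentation ideal. By (7), $x\mapsto f(\lambda+x)$ is therefore a polynomial on $\Gamma$.

Let $b$ be its degree and $\Phi$ its leading homogeneous part. Taking $V=\mathfrak g$ in (7) shows that $\sum_\alpha\partial_\alpha^2\Phi=0$, where $\alpha$ runs over the roots. Thus $\Phi$ is harmonic for a Weyl-invariant Euclidean structure on $\Gamma_{\mathbb R}$.

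We will prove that
$$n-d\le b\le n-\delta(N),$$
which gives the theorem.

#### 4.4.3. The first inequality

Let $\mathcal F\ell$ be the flag scheme over $\mathcal O_E$. Choose an ample line bundle $\mathcal L$ whose section ring $S=\bigoplus S_t$ is generated in degree one. Let $\kappa$ be the highest weight of $S_1[1/p]$.

Regard $N$ as an abstract $U_\lambda$-module. Let $\mathcal N$ be its algebraic Beilinson–Bernstein localization on $\mathcal F\ell_E$, and put $N_t=H^0(\mathcal L^t\otimes\mathcal N)$. By [BB], $N_0=N$ and $N_t=T_\lambda^{\lambda+t\kappa}N$. The multiplication map $S_t\otimes N\to N_t$ is the projection onto this summand. Hence $d(N_t)=d$ and $e(N_t)=f(\lambda+t\kappa)$.

Let $N_t^+$ be the image of $S_t\otimes N^+$. It is a lattice in $N_t$. Since $p^mL$ acts trivially on $S/\pi$, the sum $\bigoplus N_t^+/\pi$ is a finitely generated graded module over $(S/\pi)\otimes k[\mathbb A]$. It defines a coherent sheaf $\mathcal G$ on $\mathcal F\ell_k\times\mathbb A$. For $t\gg0$, the pushforward of $\mathcal G(t)$ to $\mathbb A$ is $N_t^+/\pi$.

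The image of $\operatorname{Supp}\mathcal G$ in $\mathbb A$ thus has dimension $d$. Choose a component $Z$ of $\operatorname{Supp}\mathcal G$ whose image has dimension $d$. At the generic point of this image, the length of $N_t^+/\pi$ is a Hilbert polynomial in $t$, of degree at least $\dim Z-d$. So $b\ge\dim Z-d$, and it suffices to prove that $\dim Z\ge n$.

Choose a Weyl translate of the big cell that meets the projection of $Z$. It is the nonvanishing locus of an extremal vector $a\in S_1$, and has coordinate ring $\mathcal O_E[x_1,\dots,x_n]$. Let $N^\circ$ be the degree zero part of $(\bigoplus N_t^+)[1/a]$. This is the $\mathcal O_E[x]$-submodule generated by $N^+$ in the sections of $\mathcal N$ over the cell. It is $p$-torsion-free, and $N^\circ/\pi$ is the restriction of $\mathcal G$.

On the cell, twisted differential operators form a Weyl algebra. The subalgebra generated by $\mathcal O_E[x]$ and $p^mL$ is
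$$\mathcal W=\mathcal O_E\langle x_i,\ p^m\partial_i\rangle.$$
Indeed, $p^mL\subset\mathcal W$ because $p^m\lambda$ is integral. Conversely, a unipotent subgroup acts simply transitively on the cell, so its vector fields span all vector fields over $\mathcal O_E[x]$.

Thus $N^\circ$ is a $\mathcal W$-module, and $\mathcal O_E[x]\otimes k[\mathbb A]$ acts on $N^\circ/\pi$ through its quotient $\mathcal W/\pi$. The $p$-adic completion of $N^\circ$ is then finitely generated and $p$-torsion-free over $\widehat{\mathcal W}$. Lemma A.1 gives $\dim Z\ge n$.

#### 4.4.4. The second inequality

Let $\Omega\subseteq\Gamma_{\mathbb R}$ be the open dominant chamber for $W_\lambda$. For $y,w\in W_\lambda$, put $m_{yw}=[\Delta(y\lambda):L(w\lambda)]$, and let $(a_{wy})$ be the inverse matrix. For $x\in\Gamma_{\mathbb R}$ and $s\in\mathbb R$, define
$$\Phi_w(x)=\sum_ym_{yw}\Phi(yx),\qquad\chi_w(x,s)=\sum_ya_{wy}\exp\big(s\langle yx,\rho^\vee\rangle\big).$$

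We first show that both are nonnegative for $x\in\Omega$ and $s>0$. Take $x\in\Gamma\cap\Omega$, and put $\mu=\lambda+x$. BGG reciprocity and (P3) give
$$\sum_ym_{yw}f(y\mu)=e(\theta_{w\mu}N)=e(T_\lambda^\mu\theta_{w\lambda}N)\ge0.$$
Replacing $x$ by large multiples, we get $\Phi_w\ge0$ on $\Omega$. By (6) and exactness of translation, the left side for $w=w_1$ is at least $e(T_\lambda^\mu N)=f(\mu)$. So $\Phi_{w_1}\ge\Phi\ge0$ on $\Omega$. In particular, $\Phi_{w_1}\ne0$.

Similarly, the character formula for $L(w\mu)$ gives
$$\sum_ya_{wy}\exp\big(s\langle y\mu-w\mu,\rho^\vee\rangle\big)=\prod_{\alpha>0}\big(1-e^{-s\langle\alpha,\rho^\vee\rangle}\big)\sum_{j\geq 0}\dim L(w\mu)_j\,e^{-sj}.\tag{8}$$
Here $j$ is the height below the highest weight, and the pairings on the left are integers. The right side is positive. Replace $(x,s)$ by $(lx,s/l)$ and let $l\to\infty$. This gives $\chi_w(x,s)\ge0$, first for $x\in\Gamma\cap\Omega$ and then, by scaling and density, on all of $\Omega$.

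Let $\mathbb B$ be the Euclidean unit ball. Since the two matrices are inverse,
$$\sum_w\int_{\mathbb B\cap\Omega}\Phi_w(x)\chi_w(x,s)\,dx=\int_{\mathbb B}\Phi(x)\exp\big(s\langle x,\rho^\vee\rangle\big)\,dx.$$
A homogeneous harmonic polynomial of degree $b$ is orthogonal on $\mathbb B$ to all polynomials of lower degree. So the right side is $O(s^b)$ as $s\to0$. Each term on the left is nonnegative, so each is $O(s^b)$.

Write $\chi_{w_1}(x,s)=s^{b'}q(x)+O(s^{b'+1})$, with $q$ a nonzero polynomial. Then $q\ge0$ on $\Omega$, so $\int_{\mathbb B\cap\Omega}\Phi_{w_1}q>0$. This forces $b'\ge b$.

The coefficients of $s^j$ in $\chi_{w_1}(x,s)$, for $j<b'$, vanish as polynomials in $x$. They therefore also vanish at $x=\lambda$. So for $w=w_1$ and $\mu=\lambda$, the left side of (8) vanishes to order at least $b'$ at $s=0$. Taking $s=1/l$, we find
$$\sum_{j\le l}\dim L(w_1\lambda)_j=O(l^{\,n-b'}).$$
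By (6), $\delta(N)\le n-b'\le n-b$. This completes the proof of Theorem 4.2, and with it that of Theorem 2.1. ∎

## 5. Remarks

### 5.1. Relation to earlier work on the upper bound

The calculation in §3.4.3 is our counterpart of the symbol calculation in [Yan, §4.4]. The Jacobson–Morozov filtration replaces the Hilbert–Mumford cocharacter of [Yan, §3.2]. For Iwasawa modules, the use of symbols at several radii is due to Sorgdrager [Sor], for Casimir elements in rank one. Passing to a curve over $\mathbb Q_p$ keeps the Lie theory in characteristic zero, which is why we need no condition on $p$. Theorem 2.1 contains the inequality $d(\Pi)\le n$ asked about in [DPS, Remark 6.2].

Proposition 3.3 is modelled on the dimension formula for the global nilpotent cone [Lau, Gin]. Lemma 3.5 is in the spirit of the Jacobian criterion of [FS]. Higgs bundles on the Fargues–Fontaine curve are studied, for other purposes, in [Fon].

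### 5.2. Relation to earlier work on the lower bound

Multiplicity polynomials of coherent families go back to Vogan [Vog] and Joseph [Jos], and the polynomial $q$ in §4.4.4 is of the kind used in Joseph's work on Goldie ranks. Their relation to fibres of the Springer map comes from the work of Borho–Brylinski [BoB]. Localization on the flag variety is also the method of [AW]. Our additional step is to compare the two estimates for $b$, which brings in the annihilator.

### 5.3. The hypothesis

Some finiteness assumption on the centre is necessary. The space of continuous functions on $H$ has dimension $g$ and zero annihilator, so the formula fails for it. We also do not determine which Galois-stable orbits occur for a given group.

## A. Appendix

Let $\widehat{\mathcal W}$ be the $p$-adic completion of the algebra $\mathcal W$ of §4.4.3. Its reduction $\overline{\mathcal W}$ is a polynomial ring in $2n$ variables. By [AW, Corollary 7.4], if a finitely generated left or right $\widehat{\mathcal W}$-module is nonzero and $p$-torsion-free, then the support of its reduction has dimension at least $n$. We need this for each component. The deduction is the usual Ext argument of Kashiwara and Gabber.

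**Lemma A.1.** *Let $Q$ be a finitely generated $p$-torsion-free $\widehat{\mathcal W}$-module. Then every component of $\operatorname{Supp}(Q/\pi)$ has dimension at least $n$.*

*Proof.* Let $\mathfrak q$ be the generic point of a component of codimension $r$. Put $\mathcal E^i=\operatorname{Ext}^i(Q,\widehat{\mathcal W})$ and $\overline{\mathcal E}^i=\operatorname{Ext}^i_{\overline{\mathcal W}}(Q/\pi,\overline{\mathcal W})$. There are exact sequences
$$0\to\mathcal E^i/\pi\to\overline{\mathcal E}^i\to\mathcal E^{i+1}[\pi]\to0.$$
The module $\overline{\mathcal E}^i$ is supported in codimension at least $i$. It is nonzero at $\mathfrak q$ exactly when $i=r$.

For $j\gg0$, the module $\mathcal E^{r+1}[\pi]$ embeds in $\mathcal E^{r+1}/\pi^j$, which is filtered by quotients of $\mathcal E^{r+1}/\pi$. So it vanishes at $\mathfrak q$. Hence $\mathcal E^r/\pi$ is nonzero at $\mathfrak q$.

On the other hand, $\mathcal E^r[\pi]$ is a quotient of $\overline{\mathcal E}^{r-1}$, so it vanishes at $\mathfrak q$. If $\mathcal E^r$ were $p$-power torsion, it would be filtered by submodules of $\mathcal E^r[\pi]$, and $\mathcal E^r/\pi$ would vanish at $\mathfrak q$.

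The $p$-torsion-free quotient of $\mathcal E^r$ is therefore nonzero. Its reduction is supported in dimension at most $2n-r$. The theorem of Ardakov–Wadsley gives $2n-r\ge n$. ∎
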